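\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\D{\mathbb{D}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\C{\mathbb{C}}
\def\V{\mathbf{V}}
\def\bA{\mathbf{A}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}

\title{The isoperimetric problem in the Brownian disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Brownian disk with boundary size $z$ and volume $v$, we show that the smallest ratio between the length of a Jordan curve and the volume it encloses is distributed as $\sqrt{6z\mathbf e}/v$, where $\mathbf e$ is a standard exponential variable. More generally, we identify the law of the convex minorant of the isoperimetric profile. The optimal sets form an increasing sequence, whose volumes and perimeters are explicit functions of independent exponential and Gaussian variables. These results come from exact formulas for minimal cuts in planar maps, which also give the limiting distribution of the Cheeger constant of large quadrangulations with a boundary.
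\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The purpose of this article is to compute how much volume can be enclosed by short curves in the Brownian disk. Le Gall and Riera \cite{LGR}, following the discrete results of \cite{BCK}, showed that slicing the Brownian disk along the level sets of the distance from the boundary produces an explicit growth-fragmentation process. The boundaries of these slices are fractal curves. We consider instead the slicing by the curves that realize the best trade-off between length and enclosed volume, and we prove that it is exactly solvable too. This is less expected, since the optimization is over all closed curves and involves both the metric and the volume measure. Work on isoperimetry in Brownian geometry \cite{Kri,LGL,Leh,Rie} has so far provided orders of magnitude. As far as we know, neither the distribution of an isoperimetric constant nor its convergence along random maps had been obtained.

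Let $\D=\D_{z,v}$ be the Brownian disk with boundary size $z>0$ and volume $v>0$, normalized as in \cite{BM1,LGR}, and let $\V$ be its volume measure. This random geodesic space is homeomorphic to the closed unit disk of $\C$, with which we identify it. A \emph{Jordan domain} is the open set $A$ surrounded by a simple closed curve of $\D$, and $|\partial A|$ denotes the length of this curve for the metric of $\D$. Note that $z$ is not a length in this sense: the boundary of $\D$ has Hausdorff dimension $2$. The \emph{Cheeger constant} \cite{Che} of $\D$ is
$$h:=\inf\Big\{\frac{|\partial A|}{\V(A)}: A\hbox{ Jordan domain}\Big\}.$$

\begin{theorem}\label{main1}
Almost surely the infimum defining $h$ is attained, and, for every $\kappa\geq0$,
$$\P(h>\kappa)=\exp\Big(-\frac{\kappa^2v^2}{6z}\Big).$$
\end{theorem}

Theorem \ref{main1} describes the first step of a process. Call \emph{region} a countable, possibly finite or empty, family $\bA=(A_k)$ of Jordan domains, and set $\ell(\bA)=\sum_k|\partial A_k|$ and $[\bA]=\bigcup_kA_k$. For $\kappa\geq 0$, let
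\begin{equation}\label{defF}
F(\kappa):=\inf_{\bA}\Big(\ell(\bA)+\kappa\,\V(\D\backslash[\bA])\Big).
\end{equation}
So one pays for the length of a fence, and one pays $\kappa$ for each unit of volume left outside. The function $F$ is concave, $F(0)=0$, and $F(\kappa)=\kappa v$ if and only if $\kappa\leq h$.

\begin{theorem}\label{main2}
Almost surely, there are two sequences $0=\kappa_0<\kappa_1<\cdots\uparrow\infty$ and $v=v_0>v_1>\cdots\downarrow0$ such that $F$ is affine with slope $v_i$ on $[\kappa_i,\kappa_{i+1}]$, for every $i\geq0$. The variables
$$\mathbf e_i:=\frac{F(\kappa_i)^2-F(\kappa_{i-1})^2}{6z}\,,\qquad \mathbf g_i:=\frac{z^2}{v_i}-\frac{z^2}{v_{i-1}}\,,\qquad i\geq1,$$
are all independent. Each $\mathbf e_i$ is exponential with mean $1$, and each $\mathbf g_i$ is the square of a standard Gaussian variable.

Moreover the infimum in \eqref{defF} is always attained. Up to $\V$-negligible sets, all regions that are optimal for some $\kappa\in(\kappa_i,\kappa_{i+1})$ have the same union $\mathcal A_i$, and $\mathcal A_1\subset\mathcal A_2\subset\cdots$. These regions have volume $v-v_i$ and length $F(\kappa_i)-\kappa_iv_i$.
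\end{theorem}

Since $\kappa_{i+1}-\kappa_i=(F(\kappa_{i+1})-F(\kappa_i))/v_i$, the theorem specifies the law of $F$ completely. It can be rephrased in terms of the \emph{isoperimetric profile}
$$I(u):=\inf\{\ell(\bA):\V([\bA])\geq u\},\qquad 0\leq u<v.$$
The greatest convex minorant of $I$ is the polygonal line with vertices $(v-v_i,F(\kappa_i)-\kappa_iv_i)$, $i\geq 0$, and these vertices lie on the graph of $I$.

The free Brownian disk $\D_z$ is obtained by giving $v$ the density $z^3(2\pi)^{-1/2}v^{-5/2}e^{-z^2/2v}$. The previous statements hold for $\D_z$ conditionally on its volume. We mention two consequences.

\begin{corollary}\label{coro}
{\rm(i)} In the free Brownian disk, the proportions $(v_{i-1}-v_i)/v$, $i\geq1$, of the volume in the layers $\mathcal A_i\backslash\mathcal A_{i-1}$ have the law of a size-biased ordering of the Poisson--Dirichlet distribution with parameters $(1/2,1)$. In particular $\V(\mathcal A_1)/v$ has the Beta$(1/2,3/2)$ distribution.

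\noindent{\rm(ii)} Almost surely, $\ve\,I(v-\ve)^2\longrightarrow\frac83\,z^3$ as $\ve\to0$.
\end{corollary}

Let us turn to discrete models. If $A$ is a set of faces of a planar map, we write $|\partial A|$ for the number of edges having exactly one side in $A$. Let $Q_n$ be a uniform quadrangulation with $n$ inner faces and a boundary of length $2p_n$, where $p_n\sim z\sqrt{2n}$. With $a_n=(8n/9)^{1/4}$, set
$$F_n(\kappa):=\min_A\Big(\frac{|\partial A|}{a_n}+\kappa\Big(1-\frac{|A|}{n}\Big)\Big),\qquad h_n:=\frac n{a_n}\,\min_{A\neq\varnothing}\frac{|\partial A|}{|A|},$$
where $A$ runs over sets of inner faces.

\begin{theorem}\label{main3}
Jointly with the convergence in distribution of the rescaled maps $Q_n$ to $\D_{z,1}$, $F_n$ converges to $F$ locally uniformly, and $h_n$ converges to $h$. In particular, for $x\geq0$,
$$\P\Big(\min_{A\neq\varnothing}\frac{|\partial A|}{|A|}>\frac{2x\sqrt{p_n}}{n}\Big)\longrightarrow e^{-x^2}.$$
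\end{theorem}

The Gaussian tail originates in the following identity, which holds for any even face degrees.

\begin{theorem}\label{main4}
Consider a uniform planar map with faces labeled $0,1,\ldots,n$, of respective degrees $2d_0,\ldots,2d_n$, rooted in face $0$. Let $c_1,\ldots,c_n$ be nonnegative integers and $c_0=c_1+\cdots+c_n$. Then
$$\P\Big(|\partial A|\geq2\sum_{f\in A}c_f\hbox{ for every }A\subset\{1,\ldots,n\}\Big)=\prod_{f=0}^n\binom{2d_f-1}{d_f-c_f}\bigg/\binom{2d_f-1}{d_f}.$$
\end{theorem}

We now outline the proof of Theorem \ref{main2}. The minimization in \eqref{defF} is a minimal cut problem. Its dual asks how much flow, produced uniformly in the disk, can be carried to the boundary (see \cite{Str} for Euclidean domains). In the quadrangulation, we add small sources one at a time at random places, and we follow the part of the dual map from which more flow can still be sent out. This part is a map with holes. We count such maps by a product formula (Proposition \ref{count}), and deduce that the size of the unsaturated part is an explicit Markov chain (Proposition \ref{markov}). The steps of the chain are of two kinds. Most are negligible, and the few others give the slopes $v_i$ in the scaling limit. Because these large steps are few, the minimal cut is essentially made of a bounded number of closed paths, and this allows us to pass to the Brownian disk.

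Let us discuss earlier work. Krikun \cite{Kri} constructed short separating cycles in the uniform infinite quadrangulation. Le Gall and Leh\'ericy \cite{LGL} proved that their length is of the optimal order, and obtained an isoperimetric inequality with logarithmic corrections. Leh\'ericy \cite{Leh} bounded the bottlenecks of finite quadrangulations up to subpolynomial factors. Riera \cite{Rie} found the exact logarithmic corrections in the Brownian plane. Exact laws were known for cycles that separate prescribed points or faces, with no condition on the volume \cite{BG,BF1,BGM}. In particular the case of Theorem \ref{main4} where a single $c_f$, $f\geq1$, is nonzero belongs to the enumeration of annular maps by separating girth \cite{BF1}. Bernardi and Fusy \cite{BF2} gave bijections for maps whose cycle lengths are bounded below by enclosed charges, a condition of the same kind as in Theorem \ref{main4}. Our counting argument extends Schaeffer's proof \cite{Sch} of Tutte's formula for slicings \cite{Tut}, and relies on the general theory of blossoming trees \cite{Ber,AP}. Augmenting paths and the nesting of parametric minimal cuts \cite{GGT} are classical tools of network flow theory.

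Our method has two limitations. It gives the convex minorant of $I$, but not the values of $I$ between the vertices. It also needs a boundary to absorb the flow, so it does not give the law of the two-sided Cheeger constant of the Brownian sphere.

The paper is organized as follows. Section \ref{sec:pre} collects the known results that we use. Section \ref{sec:count} contains the enumeration and the proof of Theorem \ref{main4}. The Markov chain is studied in Section \ref{sec:sat}, and its scaling limit in Section \ref{sec:scal}. Section \ref{sec:curves} compares discrete cuts with Jordan curves. The other results of this introduction are proved in Section \ref{sec:proofs}. A fact of plane topology is checked in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Quadrangulations and Brownian disks}\label{sec:disk}

A quadrangulation with a boundary is a planar map with a distinguished outer face, rooted at a corner of this face, whose other faces (the inner faces) have degree $4$. The boundary need not be simple. The map $Q_n$ has $2n+p_n$ edges and $n+p_n+1$ vertices. We write $\partial Q_n$ for the set of vertices of its outer face.

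The space $\D_{z,v}$ is obtained from $\D_{z/\sqrt v,1}$ by multiplying distances by $v^{1/4}$ and volumes by $v$. Theorems \ref{main1} and \ref{main2} are compatible with this scaling, so \emph{we take $v=1$ until Section \ref{sec:cor}}. We use three facts.
\begin{enumerate}
\item[(a)] Equip the vertex set of $Q_n$ with $a_n^{-1}$ times the graph distance, $n^{-1}$ times the counting measure, and the marked set $\partial Q_n$. It converges in distribution to $(\D,\V,\partial\D)$ in the marked Gromov--Hausdorff--Prokhorov topology \cite[Theorem 1.1]{BM2}.
\item[(b)] There is a homeomorphism from $\D$ onto the closed unit disk, mapping $\partial\D$ onto the unit circle \cite{Bet,BM1,BM2}.
\item[(c)] Almost surely, the largest volume of a ball of radius $r$ in $\D$ is $O(r^{4-u})$, for every $u>0$ \cite[Section 3]{GM}. Consequently, every curve of finite length has zero volume.
\end{enumerate}
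By Skorokhod's theorem, we assume that (a) holds almost surely. We can then embed all these spaces isometrically in a compact metric space, in such a way that $Q_n\to\D$ and $\partial Q_n\to\partial\D$ for the Hausdorff distance and that the measures converge weakly.

We attach to every inner face one of its vertices, and to every edge $e$ one of its endpoints $e^-$. The uniform probabilities on inner faces and on edges then become measures on vertices.

\begin{lemma}\label{measures}
Both of these measures converge weakly to $\V$.
\end{lemma}

\proof Let $X$ be a set of vertices and let $\mathcal F$ be the set of inner faces incident to $X$. If $\mathcal F\neq\varnothing$, the edges of these faces form a planar graph with, say, $s$ vertices, $e$ edges and $|\mathcal F|+f$ faces. All faces have degree at least $2$, so $2e\geq4|\mathcal F|+2f$, and Euler's formula gives $s\geq2+e-|\mathcal F|-f>|\mathcal F|$. Hence $|\mathcal F|$ is at most the number of vertices within graph distance $2$ of $X$. Counting sides of edges, we also see that at most $2|\mathcal F|+p_n$ edges have an endpoint in $X$. For both measures, the limsup of the mass of a closed set $K$ is therefore at most $\V(K)$. \endproof

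\subsection{Orientations of planar maps}\label{sec:orient}

We will use the following two elementary remarks about directed graphs.
\begin{enumerate}
\item[(O1)] Two orientations with the same outdegrees differ by the reversal of edge-disjoint directed cycles. The set of vertices reachable from a given vertex is thus the same for both.
\item[(O2)] If a simple directed path $P$ ending at $y$ is reversed, every vertex that was reachable from a vertex of $P$ becomes reachable from $y$. To see this, cut a path leading to that vertex at its last visit to $P$.
\end{enumerate}
A plane map is a planar map with a marked face, drawn as the unbounded one. In an oriented plane map with a spanning tree, an edge outside the tree is called \emph{clockwise} if the cycle it forms with the tree has its interior on the right of the edge.

\begin{proposition}[\cite{Fel,Ber,AP}]\label{blossom}
Consider a plane map with a distinguished vertex $\rho$, and an orientation for which all vertices are reachable from $\rho$. There is a unique pair consisting of an orientation with the same outdegrees and a spanning tree directed away from $\rho$, such that all edges outside the tree are clockwise.
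\end{proposition}

Indeed, exactly one orientation with these outdegrees has no counterclockwise directed cycle \cite{Fel}, and it has exactly one such tree by \cite[Theorem 2.3]{AP}. (That theorem is stated for trees directed towards the root; reverse all edges and reflect the plane.) Conversely, the orientation in such a pair has no counterclockwise cycle: the dual spanning tree, explored from the unbounded face, enters the interior of any cycle by crossing an edge from left to right.

\section{Counting maps with holes}\label{sec:count}

Let $\mathcal V$ be a finite set and $\rho\notin\mathcal V$. Suppose that we are given integers $\delta_x\geq1$ and $o_x\geq0$ for $x\in\mathcal V\cup\{\rho\}$, and positive integers $b_1,\ldots,b_k$, where $k\geq0$. We assume that $o_\rho\geq1$ and that
\begin{equation}\label{balance}
\sum_x\delta_x=2U+b_1+\cdots+b_k\,,\qquad\hbox{where }U:=\sum_xo_x .
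\end{equation}
We call these data a \emph{type}. A \emph{network} of this type is a planar map with vertex set $\mathcal V\cup\{\rho\}$, with additional dangling half-edges called \emph{stems} inserted in its corners, such that:
\begin{itemize}
\item each vertex $x$ has $\delta_x$ half-edges, stems included, and one half-edge of $\rho$ is distinguished;
\item exactly $k$ faces contain stems; they are called \emph{holes}, they are numbered, and the $i$-th one contains $b_i$ stems;
\item the edges can be oriented so that each vertex $x$ has outdegree $o_x$ and is reachable from $\rho$.
\end{itemize}
Stems are regarded as incoming. The orientation is not part of the data. A network has $U$ edges and $\phi:=U-|\mathcal V|+1$ faces.

\begin{proposition}\label{count}
The number of networks of the given type is
$$o_\rho\binom{\delta_\rho}{o_\rho}\,\frac{(U-1)!}{(\phi-k)!}\,\prod_{x\in\mathcal V}\binom{\delta_x-1}{o_x},$$
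which is understood as $0$ if $k>\phi$.
\end{proposition}

The point of this formula is that the holes are counted as if they were simply marked faces.

\proof We count networks with a marked face, which may or may not be a hole. Apply Proposition \ref{blossom}, and split every edge outside the spanning tree into an outgoing half-edge, called a \emph{bud}, and an incoming half-edge, called a \emph{leaf}. Stems are also called leaves. We get a plane tree directed away from $\rho$, with $\phi-1$ buds and $\phi-1+\sum b_i$ leaves, in which $x$ has degree $\delta_x$ and outdegree $o_x$.

Let us count these trees. The positions of the outgoing half-edges can be chosen in $\binom{\delta_\rho}{o_\rho}$ ways at $\rho$, and in $\binom{\delta_x-1}{o_x}$ ways at $x\neq\rho$. It remains to choose a plane forest of $o_\rho$ trees, with a node having $o_x$ children for each $x\in\mathcal V$, and with $\phi-1$ unlabeled terminal nodes. By the cycle lemma there are $\frac{o_\rho}{U}\,\frac{U!}{(\phi-1)!}$ such forests.

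Now fix a tree. To recover a network with a marked face, each bud must be joined to a leaf by an arc turning clockwise around the tree, the arcs being nested or disjoint. The remaining leaves are the stems. Every bounded face lies immediately to the right of a unique arc, so the faces are indexed by the buds and a symbol $\infty$. The numbering of the holes thus defines an injection $\iota$ from $\{1,\ldots,k\}$ to this set of $\phi$ indices.

Each injection comes from exactly one system of arcs. Indeed, read buds and leaves clockwise around the tree. Replace each leaf by a closing parenthesis, the bud $\iota(i)$ by $1+b_i$ consecutive opening parentheses, and every other bud by one opening parenthesis. This cyclic word has a unique noncrossing matching of the opening parentheses with closing ones that leaves no unmatched parenthesis inside a matched pair. The outermost parenthesis of a bud gives its arc, and its other parentheses designate the stems of its face. By \eqref{balance}, the number of unmatched leaves is $b_i$ if $\iota(i)=\infty$, and $0$ if $\infty$ is not in the range of $\iota$. These are the stems of the unbounded face. Conversely, any suitable system of arcs yields such a matching.

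By the uniqueness in Proposition \ref{blossom}, networks with a marked face are therefore in bijection with pairs made of a tree and an injection. There are $\phi!/(\phi-k)!$ injections, and we finally divide by $\phi$. \endproof

\noindent\emph{Proof of Theorem \ref{main4}.} Both sides vanish if $c_f>d_f$ for some $f\geq0$, so we exclude this case. Consider the dual map, and let $\rho$ be the vertex dual to face $0$. Set $o_\rho=d_0+c_0$, and $o_f=d_f-c_f$ for $f\geq1$. By Hakimi's theorem \cite{Hak}, an orientation with these outdegrees exists if and only if every vertex set $Y$ spans at most $\sum_{x\in Y}o_x$ edges. This is automatic if $\rho\in Y$, and otherwise it reads $|\partial Y|\geq2\sum_{f\in Y}c_f$.

In such an orientation every vertex is reachable from $\rho$. Otherwise some edges would leave the set of unreachable vertices and none would enter it, although its vertices have indegree at least equal to their outdegree. So the maps satisfying the condition of the theorem are dual to the networks without holes of this type. All maps are obtained by taking $c_f=0$, and the values of $U$ and $\phi$ are the same in both cases. We conclude by Proposition \ref{count} and the identity $(d_0+c_0)\binom{2d_0}{d_0+c_0}=2d_0\binom{2d_0-1}{d_0-c_0}$. \hfill$\square$

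\section{Saturating a quadrangulation}\label{sec:sat}

In this section $n$ is fixed, and we write $Q=Q_n$ and $p=p_n$. We label the inner faces uniformly at random. We let $G$ be the dual map and $\rho$ the vertex dual to the outer face, and we identify edges of $G$ with edges of $Q$.

\subsection{Cutting an edge}\label{sec:cut}

For $0\leq C\leq p-1$, say that a network has \emph{level} $C$ if $\rho$ has degree $2p$ and outdegree $q:=p-C$, the other vertices have degree $4$ and outdegree $2$, and the holes contain even numbers $2m_1,\ldots,2m_k$ of stems. By \eqref{balance}, $m_1+\cdots+m_k=C$. If $N=|\mathcal V|$, then
$$U=2N+q\,,\qquad\phi=N+q+1.$$
An Eulerian orientation of a connected graph is strongly connected. Hence $G$ is uniform among networks of level $0$ with $\mathcal V=\{1,\ldots,n\}$.

Let $M$ be a network of level $C\leq p-2$ and let $e$ be an edge of $M$. Orient $M$, insert a vertex $s$ (a \emph{source}) in the middle of $e$, and reverse a simple directed path from $\rho$ to $s$. Now $s$ has outdegree $2$, $\rho$ has outdegree $q-1$, and the other outdegrees are unchanged. Let $X$ be the set of vertices reachable from $\rho$. By (O1), it only depends on $M$ and $e$. Let $H$ be its complement, which contains $s$. All edges between $H$ and $X$ point to $X$. We define $M'$ as the map induced on $X$, where all remaining half-edges at vertices of $X$ are kept as stems. We say that $M'$ is obtained by \emph{cutting} $e$.

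By (O2), every vertex is reachable from $s$, and a directed path from $s$ to a vertex of $H$ stays in $H$. So $H$ is connected and lies in a single face $f$ of $M'$. Collapse the complement of $f$ to a single vertex $\sigma$. This gives a network $R$ with root vertex $s$, in which $\sigma$ has outdegree $0$ and its half-edges correspond to the stems of $M'$ in $f$. To distinguish a half-edge of $s$, we assume that $e$ comes with an arbitrary direction. The holes of $R$ are the holes of $M$ contained in $f$. Let $S$ be the set of their indices, and let $W=H\backslash\{s\}$. Relation \eqref{balance} for $R$ shows that $\sigma$ has degree $2m_S$, where
\begin{equation}\label{mS}
m_S:=1+\sum_{i\in S}m_i .
\end{equation}
So $M'$ has level $C+1$. Its holes are $f$, which we number last, and the holes of $M$ with index outside $S$. Given the type of $M$, the types of $M'$ and $R$ are determined by $(W,S)$.

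\begin{lemma}\label{decomp}
Fix the type of $M$ and the pair $(W,S)$. Then the map $(M,e)\mapsto(M',R)$, with $e$ a directed edge, is $2m_S$-to-one onto the set of pairs of networks of the corresponding types.
\end{lemma}

\proof Given $(M',R)$, there are $2m_S$ ways of identifying the half-edges of $\sigma$ with the stems of $f$ that respect planarity. They give distinct maps, since $M'$ and $R$ are rooted. Orient the glued map using orientations of $M'$ and $R$. The set of vertices reachable from $\rho$ is the vertex set of $M'$, and every other vertex is reachable from $s$.

There is a directed path from $s$ to $\rho$. If not, the vertices reachable from $s$ would form a set that no edge leaves, and whose total outdegree exceeds its total indegree (stems included) by $2$. Reverse a simple such path and erase $s$. By (O2) we get a network $M$ of the prescribed type with a directed edge $e$, and cutting $e$ gives back $(M',R)$. \endproof

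\subsection{The Markov chain}

Set $G_0=G$. For $C\leq p-2$, let $G_{C+1}$ be obtained from $G_C$ by cutting a uniform edge. We call this operation \emph{step} $C$. Let $N_C$ be the number of vertices of $G_C$ other than $\rho$. We write
$$B(q,N):=\frac{q\,(2N+q-1)!}{N!\,(N+q)!}$$
for the number of sequences of $q$ plane trees with $N$ edges in total. For $0\leq w\leq N$, set
$$\pi^{\rm s}_{q,N}(w):=\frac{B(2,w)\,B(q-1,N-w)}{B(q+1,N)}\,,\qquad
\pi^{\rm l}_{q,N}(w):=\frac{\binom{2w+1}{w}\,B(q-1,N-w)}{\binom{2N+q}{N}}.$$
Both are probability distributions. The first is the law of the number of edges in the first two trees of a uniform sequence of $q+1$ trees with $N$ edges. For the second, decompose a simple path of length $2N+q$ from $q$ to $0$ at its first visit to $1$.

\begin{proposition}\label{markov}
The process $(N_C)_{0\leq C\leq p-1}$ is a Markov chain started at $n$. With $q=p-C$,
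$$\P(N_{C+1}=N-w\mid N_C=N)=\frac{q+1}{p+C+1}\,\pi^{\rm s}_{q,N}(w)+\frac{2C}{p+C+1}\,\pi^{\rm l}_{q,N}(w).$$
\end{proposition}

\proof By Lemma \ref{decomp} and induction, given the types of $G_0,\ldots,G_C$, the network $G_C$ is uniform among networks of its type. Let us condition on these types, and fix $(W,S)$ with $|W|=w$. By Proposition \ref{count}, the numbers of choices for $M$, $M'$ and $R$ are respectively
$$q\binom{2p}{q}\frac{3^N(U-1)!}{(\phi-k)!}\,,\qquad
(q-1)\binom{2p}{q-1}\frac{3^{N-w}(U-2w-2)!}{(\phi-k-w-2+|S|)!}\,,\qquad
\frac{2\cdot3^w(2w+1)!}{(w+2-|S|)!}.$$
There are $2U$ directed edges in $M$. By Lemma \ref{decomp}, the probability of $(W,S)$ is
$$2m_S\,\frac{q-1}{p+C+1}\,\frac{(2w+1)!\,(U-2w-2)!}{U!}\,\binom{\phi-k}{w+2-|S|}.$$
From \eqref{mS} and Vandermonde's identity,
$$\sum_Sm_S\binom{\phi-k}{w+2-|S|}=\binom{\phi}{w+2}+C\binom{\phi-1}{w+1}=\binom{N+q}{w+1}\Big(\frac{N+q+1}{w+2}+C\Big).$$
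This no longer depends on the number of holes or on their sizes. Summing over the $\binom Nw$ choices of $W$, we find that the conditional probability of $N_{C+1}=N-w$ is
$$\frac{2}{p+C+1}\,\frac{\binom{2w+1}{w}B(q-1,N-w)}{\binom{2N+q}{N}}\,\Big(\frac{N+q+1}{w+2}+C\Big).$$
This is the stated formula, because $B(2,w)=\frac2{w+2}\binom{2w+1}w$ and $B(q+1,N)=\frac{q+1}{N+q+1}\binom{2N+q}N$. \endproof

Using extra randomness at each step, we declare the step \emph{small} or \emph{large} according to the two terms of this mixture. So the steps are large independently, with probabilities $2C/(p+C+1)$, and, given these marks, the decrements follow the kernels $\pi^{\rm s}$ and $\pi^{\rm l}$.

\subsection{Sources and cuts}

Each $G_C$ is a submap of $G$. Its edges are called \emph{active}. A step with decrement $w$ deactivates $2w+1$ edges, and they all lie in the hole created at this step. Every inactive edge lies in a hole, because $G$ is connected.

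We realize the chain as follows. Given $Q$, let $e_1,e_2,\ldots$ be independent uniform edges of $Q$. If $e_i$ is active when it arrives, it is \emph{accepted} and we cut it. Otherwise it is \emph{rejected} and nothing happens. Let $r_j$ be the number of accepted edges among $e_1,\ldots,e_j$. The procedure is continued until $p-1$ edges have been accepted.

\begin{lemma}\label{duality}
Let $j\leq p-1$.

\noindent{\rm(i)} For every set $A$ of inner faces, $2r_j\leq|\partial A|+2\,\#\{i\leq j:e_i\hbox{ has no side in }A\}$.

\noindent{\rm(ii)} A hole $f$ of $G_{r_j}$ with $2m$ stems contains exactly $m$ accepted edges. There is a closed path $\gamma_f$ of length $2m$ in $Q$ that meets every path going from an endpoint of an edge lying in $f$ to $\partial Q$.
\end{lemma}

\proof (i) Start from an Eulerian orientation of $G$ and perform the successive path reversals. We get an orientation of $G$, subdivided by the $r_j$ sources, in which sources have two outgoing edges and vertices of degree $4$ are balanced. Consider the set made of $A$ and of the $t$ sources on edges having a side in $A$. It has $|\partial A|$ boundary edges, and its net outflow is $2t$. Thus $2t\leq|\partial A|$, which gives (i).

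(ii) The first claim follows from \eqref{mS} by induction. Walk along the contour of $f$, inside $f$. Between two consecutive stems we stay in one face of $G$, that is, at one vertex of $Q$, and crossing a stem amounts to following an edge of $Q$. This defines $\gamma_f$.

Let $x$ be a vertex of $Q$ lying in $f$ but not on $\gamma_f$. Then no face of $Q$ incident to $x$ is a vertex of $G_{r_j}$. In particular $x\notin\partial Q$, and all edges at $x$ are inactive, so that all neighbors of $x$ lie in $f$. Hence a path starting in $f$ cannot reach $\partial Q$ without meeting $\gamma_f$. \endproof

\section{The scaling limit of the flow}\label{sec:scal}

Let $(\mathbf e_i,\mathbf g_i)_{i\geq1}$ be independent variables with the laws given in Theorem \ref{main2}. Define
$$y_i=\sqrt{6z(\mathbf e_1+\cdots+\mathbf e_i)}\,,\qquad\mathsf v(y)=\frac{z^2}{z^2+\mathbf g_1+\cdots+\mathbf g_i}\quad\hbox{for }y_i\leq y<y_{i+1},$$
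with $y_0=0$, and let $\Phi$ be the inverse of the function $y\mapsto\int_0^y\dd u/\mathsf v(u)$. The first part of Theorem \ref{main2} says that $F$ has the law of $\Phi$. For $\kappa>0$, put $j_n(\kappa)=\lfloor\kappa a_n/2\rfloor$. Note that
\begin{equation}\label{const}
\frac{a_n^2}{4p_n}\longrightarrow\frac1{6z}.
\end{equation}

\begin{proposition}\label{flow}
The finite-dimensional marginals of $(2r_{j_n(\kappa)}/a_n)_{\kappa>0}$ converge to those of $\Phi$.

Fix $\kappa$ and let $j=j_n(\kappa)$. Let $K_n$ be the number of large steps among the first $r_j$ steps. Let $\Delta_n$ be the number of indices $i\leq j$ such that $e_i$ is rejected because it was deactivated at a small step. Then $\E[K_n]$ and $\E[\Delta_n]$ are bounded.
\end{proposition}

\proof Fix $y>0$ and consider the steps $C\leq ya_n/2$, for which $q\sim z\sqrt{2n}$ uniformly. By \eqref{const}, the points $2C/a_n$ such that step $C$ is large converge to a Poisson process giving mean mass $u^2/6z$ to $[0,u]$, that is, to the points $y_i$. The bound on $\E[K_n]$ follows from the same computation.

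By exchangeability of the trees, $\pi^{\rm s}_{q,N}$ has mean $2N/(q+1)$. The expected total decrement due to small steps is thus $O(na_n/p_n)=o(n)$.

Consider a large step, and suppose that $N/n\to u$ and $(N-w)/n\to u'$, with $0<u'<u$. By Stirling's formula,
$$n\,\pi^{\rm l}_{q,N}(w)\longrightarrow\frac{z\sqrt u}{\sqrt{2\pi}\;u'^{3/2}\sqrt{u-u'}}\,\exp\Big(-\frac{z^2}{2u'}+\frac{z^2}{2u}\Big).$$
The change of variable $g=z^2/u'-z^2/u$ transforms this density in $u'$ into $(2\pi g)^{-1/2}e^{-g/2}$. Applying Scheff\'e's lemma at each of the large steps, we obtain that $(N_{\lfloor ya_n/2\rfloor}/n)_{y\geq0}$ converges to $\mathsf v$ in the Skorokhod sense.

Given the chain, the waiting times between successive acceptances are independent geometric variables with means $(2n+p)/(2N_C+p-C)$. Since $\mathsf v$ is positive, Chebyshev's inequality shows that the time of the $\lfloor ya_n/2\rfloor$-th acceptance, multiplied by $2/a_n$, converges to $\int_0^y\dd u/\mathsf v(u)$, jointly in $y$. Taking inverses gives the first assertion.

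Finally, the expected number of edges deactivated by small steps among the first $j$ steps is at most $j(4n/(p-j)+1)$. Each $e_i$ is uniform and independent of the past, so
$$\E[\Delta_n]\leq\frac{j^2}{2n}\Big(\frac{4n}{p-j}+1\Big),$$
which is bounded by \eqref{const}. \endproof

\section{Discrete cuts and Jordan curves}\label{sec:curves}

The arguments of this section are deterministic. We fix a realization for which (a), (b), (c) and Lemma \ref{measures} hold. By the Hausdorff convergence, every continuous path of $\D$ is a uniform limit of paths in $Q_n$, whose endpoints may be any vertices converging to its endpoints. If it has length $\ell<\infty$, we can take paths with at most $a_n(\ell+o(1))$ edges, by joining approximations of finely spaced points with geodesics. Disjoint paths of $\D$ have disjoint approximations for large $n$.

Let $O$ be an open subset of $\D$. We say that sets $Y_n$ of vertices of $Q_n$ \emph{cover $O$ eventually} if, whenever vertices $x_n$ converge along a subsequence to a point of $O$, they belong to $Y_n$ for large $n$. If $\nu_n$ are measures on the vertices of $Q_n$ converging weakly to $\nu$, this implies
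\begin{equation}\label{cover}
\liminf_{n\to\infty}\nu_n(Y_n)\geq\nu(O).
\end{equation}
Indeed, every compact subset of $O$ has a neighborhood whose vertices belong to $Y_n$ for large $n$.

\begin{lemma}\label{approx}
Let $\bA$ be a region with $\ell(\bA)<\infty$. There are sets $A_n$ of inner faces of $Q_n$ such that $\limsup|\partial A_n|/a_n\leq\ell(\bA)$, and such that the vertices whose incident faces all belong to $A_n$ cover $[\bA]$ eventually.
\end{lemma}

\proof It is enough to treat a single Jordan domain $A$. For a general region, take the union of the sets associated with its first $k_n$ domains, where $k_n$ increases slowly enough.

Choose four points $t^1,t^2,t^3,t^4$ in cyclic order on $\partial A$. Approximate the four arcs between them by paths of $Q_n$ joining vertices $t^1_n,\ldots,t^4_n$. We get a closed path $\gamma_n$ with at most $a_n(|\partial A|+o(1))$ edges. Draw $Q_n$ in the plane with the outer face unbounded, and let $A_n$ be the set of faces around which $\gamma_n$ has odd winding number. Every edge of $\partial A_n$ is used by $\gamma_n$, which gives the bound on $|\partial A_n|$.

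Let $x_n\to x\in A$. For large $n$, $x_n$ is not on $\gamma_n$, and we must show that the winding number around $x_n$ is odd. By the Schoenflies theorem, we can join $x$ to $t^1$ and to $t^3$ by paths lying in $A$ except for their endpoints. We can also join $t^2$ and $t^4$ to $\partial\D$ by possibly trivial paths, which avoid $\overline A$ except at their starting points. Approximate these four paths in $Q_n$, the last two by paths ending on $\partial Q_n$. Extend these two, inside the outer face, to a point $o$ of that face. Finally, draw any curve from $x_n$ to $o$.

We have drawn the graph $K_{3,3}$, with parts $\{t^1_n,t^3_n,o\}$ and $\{t^2_n,t^4_n,x_n\}$. For large $n$, two edges without a common vertex are disjoint unless one of them is $x_no$, because the corresponding paths in $\D$ are disjoint. Perturb the drawing slightly into general position. In any such drawing of $K_{3,3}$, the total number of crossings between edges without a common vertex is odd (the Hanani--van Kampen theorem, see \cite{Kle}). The edges having no common vertex with $x_no$ are the four arcs of $\gamma_n$. So $x_no$ crosses $\gamma_n$ an odd number of times, as required. \endproof

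\begin{lemma}\label{compact}
Fix $K$. For $n$ in a subsequence, suppose that we are given at most $K$ closed paths of $Q_n$, with total length $a_n\ell_n$, where $\ell_n\to\ell<\infty$. Let $Y_n$ be the set of vertices $x$ such that, for each of these closed paths, some path from $x$ to $\partial Q_n$ avoids it. Then there are a region $\bA$ and an open set $O$ such that
$$\ell(\bA)\leq\ell\,,\qquad\V(\D\backslash[\bA])\leq\V(O),$$
and such that $Y_n$ covers $O$ eventually along a further subsequence.
\end{lemma}

\proof By the Arzel\`a--Ascoli theorem, we may assume that the number of paths is constant and that they converge uniformly to closed curves $\gamma_k$ of $\D$, with total length at most $\ell$. Let $\Omega_k$ be the unbounded component of $\C\backslash\gamma_k$, and set $O=\D\cap\bigcap_k\Omega_k$. A point of $O$ can be joined to $\partial\D$ by a path avoiding $\gamma_k$, for each $k$. Approximating these paths shows that $Y_n$ covers $O$ eventually.

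By Lemma \ref{topo} in the Appendix, the components of $\C\backslash\overline{\Omega}_k$ are Jordan domains, whose boundaries lie in $\gamma_k$ and meet pairwise in at most one point. The length of a simple curve is its one-dimensional Hausdorff measure, so the sum of their perimeters is at most the length of $\gamma_k$. Let $\bA$ consist of all these domains, for all $k$. Then $\D\backslash[\bA]\subset O\cup\bigcup_k\gamma_k$, and the curves $\gamma_k$ have zero volume by (c). \endproof

\section{Proofs of the main results}\label{sec:proofs}

We keep the coupling of Section \ref{sec:disk}. Given $\D$ and the maps, we sample the labels of the faces and the edges $e_i$ as in Section \ref{sec:sat}. The notation $o_\P(1)$ stands for a quantity that tends to $0$ in probability. For a set $A$ of inner faces, put $c_n^\kappa(A)=|\partial A|/a_n+\kappa(1-|A|/n)$, so that $F_n(\kappa)=\min_Ac_n^\kappa(A)$.

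\subsection{The law of $F$}

\begin{proposition}\label{conv}
Fix $\kappa>0$ and let $j=j_n(\kappa)$. Then both $F_n(\kappa)$ and $2r_j/a_n$ converge in probability to $F(\kappa)$. The infimum defining $F(\kappa)$ is almost surely attained.
\end{proposition}

\proof \emph{First step.} By Lemma \ref{approx}, Lemma \ref{measures} and \eqref{cover},
\begin{equation}\label{step1}
\limsup_{n\to\infty}F_n(\kappa)\leq F(\kappa)\quad\hbox{a.s.}
\end{equation}

\emph{Second step.} Let $A$ be a minimizer of $c_n^\kappa$, chosen as a function of $Q_n$. At most $2(n-|A|)+p_n$ edges have no side in $A$. Given $Q_n$, the number of $i\leq j$ such that $e_i$ is one of them is binomial, with variance at most $j$. Lemma \ref{duality} (i) therefore gives
\begin{equation}\label{step2}
2r_j/a_n\leq F_n(\kappa)+o_\P(1).
\end{equation}

\emph{Third step.} Let $\mathcal B$ be the set of holes of $G_{r_j}$ that contain an edge deactivated at a large step. It has at most $K_n$ elements. Define $\ell_n$ and $Y_n$ as in Lemma \ref{compact}, from the paths $\gamma_f$, $f\in\mathcal B$. By Lemma \ref{duality} (ii), $a_n\ell_n$ is twice the number of accepted edges in these holes.

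Consider an index $i\leq j$ such that $e_i^-\in Y_n$. By the same lemma, $e_i$ does not lie in a hole of $\mathcal B$. So either it is an accepted edge of another hole, or $i$ is counted in $\Delta_n$. With $\nu_n:=\frac2{a_n}\sum_{i\leq j}\delta_{e_i^-}$, this shows that
\begin{equation}\label{step3}
\ell_n+\nu_n(Y_n)\leq\frac{2r_j}{a_n}+\frac{2\Delta_n}{a_n}=\frac{2r_j}{a_n}+o_\P(1),
\end{equation}
using Proposition \ref{flow}. Moreover $\nu_n\to\kappa\V$ weakly in probability, by Lemma \ref{measures} and the law of large numbers.

\emph{Fourth step.} From any subsequence, extract a further one along which $\nu_n$ and the error terms in \eqref{step2} and \eqref{step3} converge almost surely. Fix a realization and an integer $K$, and suppose that $K_n\leq K$ for infinitely many of these $n$. Among those $n$, pick a subsequence that realizes the liminf of $2r_j/a_n$ and along which $\ell_n$ converges. Lemma \ref{compact} and \eqref{cover} provide a region $\bA$ such that, with limits taken over $\{n:K_n\leq K\}$,
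$$F(\kappa)\leq\ell(\bA)+\kappa\V(\D\backslash[\bA])\leq\liminf\frac{2r_j}{a_n}\leq\liminf F_n(\kappa).$$
By \eqref{step1} and \eqref{step2}, the region $\bA$ is optimal, and both sequences converge to $F(\kappa)$ along $\{n:K_n\leq K\}$.

The variables $K_n$ are tight. By Fatou's lemma, there is almost surely a $K$ for which this set is infinite. This gives the existence of an optimal region, and shows that $F(\kappa)$ is a.s. the limsup of $F_n(\kappa)$ along the extracted sequence, hence measurable. Furthermore $\P(|F_n(\kappa)-F(\kappa)|>\ve,\,K_n\leq K)\to0$ for every $K$, and similarly for $2r_j/a_n$. We conclude by letting $K\to\infty$. \endproof

\noindent\emph{Proof of Theorem \ref{main2}.} By Propositions \ref{flow} and \ref{conv}, $F$ and $\Phi$ have the same law. This is the first part of the theorem. The functions $F_n$ and $F$ are $1$-Lipschitz, so $F_n\to F$ locally uniformly in probability. We restrict to a subsequence along which this holds almost surely.

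Optimal regions exist for all rational $\kappa$. If $\bA$ is optimal for some $\kappa\in(\kappa_i,\kappa_{i+1})$, the affine function $t\mapsto\ell(\bA)+t\V(\D\backslash[\bA])$ lies above $F$ and touches it at $\kappa$. It thus coincides with $F$ on $[\kappa_i,\kappa_{i+1}]$. This gives the volume and the length of $\bA$, and the existence of optimal regions for all $\kappa$.

It remains to prove uniqueness and nesting. Let $\bA$ and $\bA'$ be optimal for $\kappa\leq\kappa'$ respectively, with $\kappa'\in(\kappa_i,\kappa_{i+1})$. It is enough to show that $\V([\bA]\backslash[\bA'])=0$. Let $A_n$ and $A_n'$ be given by Lemma \ref{approx}. Then $c_n^\kappa(A_n)\to F(\kappa)$ and $c_n^{\kappa'}(A_n')\to F(\kappa')$. Since cuts are submodular and $\kappa\leq\kappa'$,
$$c_n^\kappa(A_n\cap A_n')+c_n^{\kappa'}(A_n\cup A_n')\leq c_n^\kappa(A_n)+c_n^{\kappa'}(A_n').$$
The terms on the left are at least $F_n(\kappa)$ and $F_n(\kappa')$, so $c_n^{\kappa'}(A_n\cup A_n')\to F(\kappa')$. Take $\kappa''\in(\kappa',\kappa_{i+1})$. The inequality $c_n^{\kappa''}(A_n\cup A_n')\geq F_n(\kappa'')$ then yields $\limsup|A_n\cup A_n'|/n\leq1-v_i$. By \eqref{cover}, $\V([\bA]\cup[\bA'])\leq1-v_i=\V([\bA'])$. \hfill$\square$

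\subsection{The Cheeger constant}

\noindent\emph{Proof of Theorem \ref{main1}.} We have $h=\kappa_1=F(\kappa_1)/v=\sqrt{6z\mathbf e_1}/v$. A region $(A_k)$ that is optimal for some $\kappa\in(\kappa_1,\kappa_2)$ is nonempty and satisfies
$$\sum_k|\partial A_k|=h\,\V\Big(\bigcup_kA_k\Big)\leq\sum_kh\,\V(A_k).$$
Since $|\partial A_k|\geq h\V(A_k)$ for each $k$, all these domains attain the infimum. \hfill$\square$

\medskip
\noindent\emph{Proof of Theorem \ref{main3}.} We have already proved the convergence of $F_n$, and Lemma \ref{approx} gives $\limsup h_n\leq h$ a.s. For the lower bound we must also exclude sets of $o(n)$ faces, which $F_n$ does not detect. We use Theorem \ref{main4} for this.

Fix $\kappa>0$, set $j=j_n(\kappa)$, and let $J$ be the set of inner faces with labels $1,\ldots,j$. Let $\mathcal E_n$ be the event that $|\partial A|\geq2|A\cap J|$ for every set $A$ of inner faces. Apply Theorem \ref{main4} with $c_f=\mathbf 1_J(f)$. All inner faces contribute a factor $1$, so that, by \eqref{const} and Theorem \ref{main1},
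\begin{equation}\label{En}
\P(\mathcal E_n)=\prod_{i=1}^{j-1}\frac{p_n-i}{p_n+i}\longrightarrow e^{-\kappa^2/6z}=\P(h\geq\kappa).
\end{equation}
If $A$ is chosen as a function of the unlabeled map, then, given this map, $|A\cap J|$ is hypergeometric, with mean $j|A|/n$ and variance at most its mean.

First take for $A$ a minimizer of $c_n^\kappa$. Then
$$\frac{|\partial A|-2|A\cap J|}{a_n}=F_n(\kappa)-\kappa+o_\P(1),$$
whose limit is negative on $\{h<\kappa\}$. So $\P(\mathcal E_n\cap\{h<\kappa\})\to0$. Together with \eqref{En}, this gives $\P(\mathcal E_n^c\cap\{h\geq\kappa\})\to0$.

Now let $\kappa'<\kappa$ and $\theta\in(\kappa'/\kappa,1)$. On the event $\{h_n<\kappa'\}$, take for $A$ a set realizing $h_n$. For large $n$, we have $1\leq|\partial A|/2\leq\theta j|A|/n$. By the Paley--Zygmund inequality, $|A\cap J|>|\partial A|/2$ with conditional probability at least $(1-\theta)^2/2$. Hence
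$$\frac{(1-\theta)^2}2\,\P(h_n<\kappa',\,h\geq\kappa)\leq\P(\mathcal E_n^c\cap\{h\geq\kappa\})\longrightarrow0.$$
This proves that $h_n\to h$ in probability. The last display of the theorem follows from \eqref{const}. \hfill$\square$

\subsection{The layers and the profile}\label{sec:cor}

\noindent\emph{Proof of Corollary \ref{coro}.} (i) In the free Brownian disk, $z^2/v$ is a $\chi^2$ variable with $3$ degrees of freedom, independent of the $\mathbf g_i$. So $z^2/v_i$ is $\chi^2$ with $i+3$ degrees of freedom. By the usual properties of gamma variables, the ratios
$$1-\frac{v_i}{v_{i-1}}=\frac{\mathbf g_i}{z^2/v_{i-1}+\mathbf g_i}\,,\qquad i\geq1,$$
are independent, with respective laws Beta$(1/2,1+i/2)$. This is the stick-breaking description of the size-biased Poisson--Dirichlet distribution with parameters $(1/2,1)$, see \cite{PY}.

(ii) Write $y_i=F(\kappa_i)$. By the law of large numbers, $y_i^2\sim6zi$ and $v_i\sim z^2/i$. The slope of $F$ at the point where it takes the value $y$ is thus equivalent to $6z^3/y^2$ as $y\to\infty$. Integrating its inverse gives $\kappa_i\sim y_i^3/(18z^3)$, and therefore $\kappa_iv_i\sim y_i/3$. By \eqref{defF}, any region of volume at least $v-v_i$ has length at least $y_i-\kappa_iv_i$, and this value is attained by Theorem \ref{main2}. So
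$$I(v-v_i)=y_i-\kappa_iv_i\sim\tfrac23\,y_i\,,\qquad v_i\,I(v-v_i)^2\longrightarrow\tfrac83\,z^3 .$$
The result follows, since $I$ is monotone and $v_{i+1}/v_i\to1$. \hfill$\square$

\section*{Appendix}

The following fact is classical. We include a proof for completeness.

\begin{lemma}\label{topo}
Let $\gamma$ be a closed curve in $\C$, and let $\Omega$ be the unbounded component of its complement. The components of $\C\backslash\overline\Omega$ are Jordan domains. Their boundaries are contained in $\gamma$, and any two of these boundaries have at most one common point.
\end{lemma}

\proof By Torhorst's theorem \cite[Chapter VI]{Why}, the boundary of a complementary component of a locally connected plane continuum is a locally connected continuum. This applies first to $\partial\Omega$. It then applies to $\partial A$ for any component $A$ of $\C\backslash\overline\Omega$, since $A$ is also a component of $\C\backslash\partial\Omega$. Note that $\partial A\subset\partial\Omega\subset\gamma$. The domain $A$ is simply connected, and by Carath\'eodory's theorem a conformal map $\varphi$ from the unit disk onto $A$ extends continuously to the unit circle. It is not constant on any arc.

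Suppose that $\varphi$ takes the same value at two points of the circle. The image of the chord between them is a simple closed curve $\Gamma$ disjoint from $\Omega$, and the two parts of the disk cut out by the chord are mapped to different sides of $\Gamma$. Both sides therefore contain points of $\partial A\subset\partial\Omega$, hence points of $\Omega$. This contradicts the connectedness of $\Omega$. So $A$ is a Jordan domain.

If the boundaries of two components $A$ and $A'$ had two common points, we could join these points by a crosscut in $A$ and by a crosscut in $A'$. Again we would get a simple closed curve disjoint from $\Omega$ with points of $\partial A$ on both sides, which is impossible. \endproof

\end{document}
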